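\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\frg{{\mathfrak g}}
\def\frh{{\mathfrak h}}
\def\frp{{\mathfrak p}}
\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\<{\langle}
\def\>{\rangle}
\def\rk{\operatorname{rk}}
\def\ad{\operatorname{ad}}
\def\End{\operatorname{End}}
\def\Ric{\operatorname{Ric}}
\def\Cas{\operatorname{Cas}}
\def\SO{\mathrm{SO}}
\def\SU{\mathrm{SU}}
\def\negl{O(m^{-\infty})}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{Dfn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title{Area-Extremality of Normal Homogeneous Spaces\\of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

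\begin{abstract}
We show that a compact homogeneous space with the metric induced by the
Killing form is strongly area-extremal in the sense of Gromov once its
dimension exceeds a universal constant. The space need not be symmetric, and
there is no condition on ranks or on an index. The result extends to normal
metrics whose scalar curvature is not too small. For the proof, we perturb a
family of twisted Dirac operators by endomorphism-valued forms of high degree,
which we construct using concentration of measure in a Clifford algebra.
\end{abstract}

\maketitle

By a theorem of Llarull~\cite{Ll}, one cannot increase the scalar curvature of
a round sphere without decreasing the area of some surface. Gromov
asked in~\cite{Gr1}, \cite{Gr2} which other metrics have this property.
Homogeneous spaces are the most natural candidates.

Let $(M,g)$ and $(N,\bar g)$ be closed connected Riemannian manifolds with
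scalar curvatures $\kappa$ and $\bar\kappa$. A smooth map $f\colon N\to M$ is
{\em area-nonincreasing\/} if $\bar g\ge f^*g$ on $\Lambda^2TN$. If both
manifolds are oriented, $f$ is {\em spin\/} if $w_2(N)=f^*w_2(M)$, and its
{\em $\hat A$-degree\/} is the $\hat A$-genus of a regular fibre.

\begin{Dfn}
A {\em comparison map\/} is an area-nonincreasing spin map $f$ of nonzero
$\hat A$-degree with $\bar\kappa\ge\kappa\circ f$. The metric $g$ is {\em
area-extremal in the sense of Gromov\/} if $\bar\kappa=\kappa\circ f$ for every
comparison map. It is {\em strongly\/} so if, in addition, every comparison map
is a Riemannian submersion.
\end{Dfn}

Taking $f=\mathrm{id}$ gives the usual notions of area-extremality and
area-rigidity among metrics on $M$. In this case our arguments do not need an
orientation.

Goette and Semmelmann~\cite{GS} proved area-extremality for manifolds with
nonnegative curvature operator and nonzero Euler number. Goette~\cite{Go}
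extended this to connections with parallel alternating torsion. His result
covers the normal homogeneous spaces $G/H$ with $\rk G=\rk H$ and, for
$f=\mathrm{id}$, certain spaces with $\rk G-\rk H=1$. He also identified two
obstacles to going further \cite[Section~6]{Go}. The index of his operator
vanishes if $\rk G-\rk H>1$. Worse, the operator has no kernel at all unless a
Weyl conjugate of the half sum of positive roots of $G$ lies in the dual of the
Cartan subalgebra of $H$. This fails, for example, for the Stiefel manifolds
$\SU(q)/\SU(l)$ with $2\le l\le q-2$.

For symmetric spaces, only the first obstacle is present. It was recently
overcome for semisimple Lie groups by Sun and Sun~\cite{SS}, and independently
in the following generality.

\begin{thm}[Cecchini, Lockman, Tony and Zeidler, \cite{CLTZ}]
Let $M$ be a compact symmetric space and let $f\colon N\to M$ be an
area-nonincreasing spin map of nonzero degree with
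$\bar\kappa\ge\kappa\circ f$. Then $\bar\kappa=\kappa\circ f$. If $M$ has
positive Ricci curvature and $\dim M\ge3$, then $f$ is a Riemannian covering.
\end{thm}

For general normal homogeneous spaces of semisimple groups, Sun and
Dai~\cite{SD} proved rigidity among invariant metrics $\bar g\ge g$. The present
paper removes both obstacles in large dimensions.

\begin{thm}\label{MainThm}
For every $\delta>0$ there is a number $m_0(\delta)$ with the following
property. Let $G$ be a compact connected nonabelian Lie group with a
bi-invariant metric, and let $b$ be the largest eigenvalue of the negative of
its Killing form. Let $H\subset G$ be a closed subgroup, and let $g$ be the
induced normal metric on $M=G/H$. If
\begin{equation*}
  m=\dim M\ge m_0(\delta)\qquad\text{and}\qquad\kappa\ge\delta\,b\,m\;,
\end{equation*}
then $g$ is area-extremal in the sense of Gromov. If moreover $\Ric>0$, then $g$
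is strongly area-extremal in the sense of Gromov.
\end{thm}

The proof is completed in Section~\ref{ProofSect}. The Ricci curvature of $G$
has maximum $b/4$, so the second hypothesis compares it with the mean Ricci
curvature of $M$. For the Killing metric it holds with $\delta=\frac14$.

\begin{cor}\label{StandardCor}
There is a universal constant $m_0$ such that every quotient $G/H$ of a compact
connected semisimple Lie group with $\dim G/H\ge m_0$, equipped with the Killing
metric, is strongly area-extremal in the sense of Gromov. In particular, for all
but finitely many compact connected simple Lie groups $G$, this holds for every
closed subgroup $H\ne G$ and every normal metric on $G/H$.
\end{cor}

This includes all but finitely many real, complex and quaternionic Stiefel
manifolds. Spaces of small dimension are covered after stabilisation.

\begin{cor}\label{StableCor}
Let $M$ be any compact normal homogeneous space with $\Ric>0$. For all large
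$k$, the $k$-fold product $M^k$ and the product of $M$ with the $k$-sphere of
radius $\sqrt k$ are strongly area-extremal in the sense of Gromov.
\end{cor}

\begin{rem}
Let us describe the proof. We lift $f$ to a map from the principal bundle $f^*G$
to $G$ and pull back the family of connections used in~\cite{SS}
and~\cite{CLTZ}. Some twisted Dirac operator in this family has a kernel. If $f$
does not increase lengths, this suffices in every dimension. But an
area-nonincreasing map may have one arbitrarily large singular value
$\lambda_1$. The lift then expands planes spanned by a horizontal and a vertical
vector, and the curvature term contains an unbounded summand linear in
$\lambda_1$.

Subtracting a horizontal one-form $\Gamma$ from the connection removes this
summand, but the estimate is then no longer sharp. We subtract a form
$\Xi\approx R\,\Gamma R$ instead, where $R$ is a cut-off operator in the
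Clifford algebra. It vanishes on those spinors for which the estimate is nearly
sharp. In large dimensions such spinors are so rare that $R$ is almost the
identity on average. This lets us arrange that $\Gamma-\Xi$ has horizontal
degree at least two, so that its pullback is controlled by areas alone. The
idea of adding a pulled-back form to the Dirac operator comes from~\cite{Go},
where it is the torsion three-form.
\end{rem}

\begin{rem}
We have not computed $m_0$, and our method says nothing in small dimensions. In
particular, we do not know if the Berger space $\SO(5)/\SO(3)$ mentioned
in~\cite{Go} is area-extremal.
\end{rem}

\section{Dirac Operators Twisted by Odd Forms}\label{FormSect}

We fix notation and compute the curvature term of a Dirac operator that is
perturbed by the pullback of an invariant form on $G$.

After passing to a finite cover and dividing out the connected normal subgroups
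contained in $H$, we may assume that $G$ is the product of a simply connected
group and a torus, and that $\frh$ acts faithfully on $\frp=\frh^\perp$. Let
$(e_A)$ be any orthonormal basis of $\frg$ adapted to $\frg=\frp\oplus\frh$.
Indices $i,j$ refer to $\frp$, the index $a$ refers to $\frh$, and capital
indices refer to $\frg$. Put $f_{ABC}=\<[e_A,e_B],e_C\>$. After rescaling, we
have
\begin{equation}\label{Normal}
  |\ad y|^2:=\sum_A|[y,e_A]|^2\le|y|^2\;,\qquad\kappa\ge\delta m\;,\qquad
  \dim G\le m^2\;.
\end{equation}
Thus the matrix $(f_{ABC})$ with rows $A$ and columns $(B,C)$ has norm at most
one. For $y\in\frp$ one has
$\Ric(y,y)=\sum_j\bigl(|[y,e_j]_\frh|^2+\frac14|[y,e_j]_\frp|^2\bigr)$, so
\begin{equation}\label{Ricci}
  2\Ric(y,y)\le|\ad y|^2\le4\Ric(y,y)\qquad\text{and}\qquad
  \sum_i|\ad e_i|^2\ge2\delta m\;.
\end{equation}

Let $V$ be a Hermitian vector space. We regard
$\cA=\C\mathrm l(\frg)\otimes\End V$ as a $C^*$-algebra acting on $S\otimes V$,
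where $S$ is a faithful Clifford module. The generators $c_A=c(e_A)$ are
skewadjoint with $c_A^2=-1$. We identify $\cA$ with the space of left invariant
$\End V$-valued forms on $G$. For $Y\in\cA$ of parity $|Y|$, interior and
exterior multiplication are the contractions
\begin{equation*}
  \iota_AY=-\tfrac12\bigl(c_AY-(-1)^{|Y|}Yc_A\bigr)\;,\qquad
  e_A\wedge Y=\tfrac12\bigl(c_AY+(-1)^{|Y|}Yc_A\bigr)=c_AY+\iota_AY\;.
\end{equation*}
Each $\iota_A$ is an odd derivation of $\cA$, and $c_A\iota_AY$ is the part of
$Y$ that contains $c_A$. The spin representation $X$ of $\frg$ is given by
$X_A=\frac14\sum f_{ABC}\,c_Bc_C$. It satisfies $[X_A,c(y)]=c([e_A,y])$. The
exterior derivative is
\begin{equation}\label{dFormula}
  d=-\tfrac12\sum f_{ABC}\;e_A\wedge e_B\wedge\iota_C
   =\tfrac12\sum e_A\wedge[X_A,\,\cdot\,]\;,\qquad dc_A=-2X_A\;.
\end{equation}

The {\em horizontal degree\/} of a monomial in distinct generators is the number
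of its factors $c_i$. For $\lambda\in\R^m$, let $T_\lambda$ multiply each
monomial by the product of the corresponding $\lambda_i$. If
$\lambda\in[-1,1]^m$, then $T_\lambda$ is a convex combination of the
automorphisms that change the signs of some $c_i$, so it is positive, unital
and contractive. We write $T_s=T_{(s,\dots,s)}$ for $s\in\R$, and $E=T_0$. Let
$\Pi$ be the projection onto horizontal degrees $0$ and $1$.

For odd selfadjoint $\Omega\in\cA$, the elements $\iota_A\Omega$ are
skewadjoint. We define
\begin{equation*}
  Q(\Omega)=\Omega^2+\sum_A(\iota_A\Omega)^2\;,\qquad
  Z_\lambda(\Omega)=\frac{\kappa_G}4+T_\lambda\,d\Omega+Q(T_\lambda\Omega)\;,
  \qquad Z(\Omega)=Z_{(1,\dots,1)}(\Omega)\;,
\end{equation*}
where $\kappa_G$ is the scalar curvature of $G$. If $\Omega=\sum c_AW_A$ is a
one-form, then $Q(\Omega)=\frac12\sum c_Ac_B[W_A,W_B]$. For odd $\Xi$, the mixed
terms in $Q(\Omega+\Xi)$ then add up to $\sum e_A\wedge[W_A,\Xi]$. Hence for a
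one-form $\Omega$,
\begin{equation}\label{Shift}
  Z_\lambda(\Omega+\Xi)=T_\lambda\bigl(Z(\Omega)+d^\Omega\Xi\bigr)
  +Q(T_\lambda\Xi)\;,\qquad
  d^\Omega=\sum_Ae_A\wedge\bigl[\tfrac12X_A+W_A,\,\cdot\,\bigr]\;.
\end{equation}

\begin{Lemma}\label{ConcaveLemma}
Let $\Omega\in\cA$ be odd and selfadjoint.
\begin{enumerate}
\item For $y\in\R$, we have
  $Z_{(y,1,\dots,1)}(\Omega)=Z(\Omega)+(y-1)\,c_1\iota_1Z(\Omega)
  +(y^2-1)\sum_A(\iota_A\iota_1\Omega)^2$.
\item For $\lambda\in\R^m$ and $\mu\in[-1,1]^m$, we have
  $Z_{\lambda\mu}(\Omega)\ge T_\mu Z_\lambda(\Omega)$, where $\lambda\mu$ is
  the componentwise product.
\end{enumerate}
\end{Lemma}

\begin{proof}
The left hand side of (1) is a quadratic polynomial in $y$. Changing the sign of
$y$ has the same effect as changing the sign of $c_1$, which identifies the
linear term. The coefficient of $y^2$ is
$(c_1\iota_1\Omega)^2+(\iota_1\Omega)^2+\sum_A(c_1\iota_A\iota_1\Omega)^2
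=\sum_A(\iota_A\iota_1\Omega)^2$. This proves (1).

This coefficient is nonpositive because each $\iota_A\iota_1\Omega$ is
skewadjoint. The same computation shows that $Z_{\lambda\mu}(\Omega)$ is concave
in each $\mu_i$ separately. The right hand side of (2) is affine in each
$\mu_i$, and both sides agree on $\{\pm1\}^m$.
\end{proof}

Now let $f\colon N\to M$ be a comparison map. Consider the principal $H$-bundle
$\hat N=f^*G$ over $N$ with its natural map $F\colon\hat N\to G$. Let $\theta$
be the left Maurer--Cartan form, and give $\hat N$ the metric
$\bar g+|F^*\theta_\frh|^2$. Both the vertical tangent bundle and the pullback
of $TM$ are trivial over $\hat N$. Hence $\hat N$ is spin. Since $F$ has the
same fibres as $f$, we can orient $\hat N$ so that both maps have the same
$\hat A$-degree.

At a point of $\hat N$, choose a horizontal orthonormal basis $(\bar e_i)$ and
the basis $(e_i)$ of $\frp$ such that $F^*\theta(\bar e_i)=\lambda_ie_i$ for
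$i\le m$, and $F^*\theta(\bar e_i)=0$ for $i>m$. We may assume that
\begin{equation}\label{Area}
  \lambda_1\ge\dots\ge\lambda_m\ge0\qquad\text{and}\qquad
  \lambda_1\lambda_2\le1\;.
\end{equation}
Let $c_i$ and $c_a$ act on the spinors at this point through $\bar e_i$ and the
vertical vector $e_a$. Then Clifford multiplication by $F^*\Omega$ is the action
of $T_\lambda\Omega$. Let $D$ be the Dirac operator on $S\hat N\otimes V$, and
put $D_\Omega=D+c(F^*\Omega)$. The next result rests on a special case of the
generalised Lichnerowicz formula, compare~\cite{AT}.

\begin{Lemma}\label{BLWLemma}
There is a unitary connection $\nabla'$ on $S\hat N\otimes V$ such that
\begin{equation*}
  D_\Omega^2=\nabla^{\prime*}\nabla'+\frac{\hat\kappa-\kappa_G}4
  +Z_\lambda(\Omega)\;.
\end{equation*}
The scalar curvature $\hat\kappa$ of $\hat N$ satisfies
$\hat\kappa-\kappa_G\ge\bar\kappa-\kappa$.
\end{Lemma}

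\begin{proof}
Put $\omega=F^*\Omega$ and $\nabla'_v=\nabla_v+c(\iota_v\omega)$. Summing over
an orthonormal frame $(v)$ that is parallel at the given point, we get
\begin{equation*}
  D\,c(\omega)+c(\omega)\,D=c(d\omega)
  -\sum_v\bigl(c(\iota_v\nabla_v\omega)+2c(\iota_v\omega)\nabla_v\bigr)\;.
\end{equation*}
Together with $D^2=\nabla^*\nabla+\hat\kappa/4$, this gives
\begin{equation*}
  D_\Omega^2=\nabla^{\prime*}\nabla'+\frac{\hat\kappa}4+c(d\omega)
  +c(\omega)^2+\sum_vc(\iota_v\omega)^2\;,
\end{equation*}
which is the first claim. The fibres of $\hat N\to N$ are totally geodesic
copies of $H$. By O'Neill's formula \cite[9.37]{Be},
\begin{equation*}
  \hat\kappa=\bar\kappa+\kappa_H
  -\frac14\sum_{i,j}\lambda_i^2\lambda_j^2\,|[e_i,e_j]_\frh|^2\;.
\end{equation*}
Subtract the same formula for $G\to M$ and use~\eqref{Area}.
\end{proof}

\section{A Family with Nonvanishing Index}\label{IndexSect}

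We recall the family of connections from~\cite{SS} and~\cite{CLTZ}, and bound
its curvature term from both sides.

Let $\omega_1,\dots,\omega_r$ be the fundamental weights of $[\frg,\frg]$, let
$\rho=\sum\omega_k$, and let $(\pi_k,V_k)$ be the fundamental representations.
From now on, $V=V_1\otimes\dots\otimes V_r$. For $\alpha\in\R^r$ put
$\pi^\alpha=\sum\alpha_k\pi_k$ and $\pi_A^\alpha=\pi^\alpha(e_A)$, and let
$\pi=\pi^{(1,\dots,1)}$. Then
$[\pi_A^\alpha,\pi_B^{\alpha'}]=\pi^{\alpha\alpha'}([e_A,e_B])$.

The Casimir operator $\Cas_\tau=\sum\tau(e_A)^*\tau(e_A)$ of a unitary
representation $\tau$ equals $|\nu+\rho|^2-|\rho|^2$ on a component of highest
weight $\nu$. If we tensor such a component with another representation, the
highest weights that occur have the form $\nu+\beta$, where $\beta$ is a weight
of the second factor. For commuting representations, we have
\begin{equation}\label{Polar}
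  2\sum\tau_1(e_A)^*\tau_2(e_A)
  =\Cas_{\tau_1+\tau_2}-\Cas_{\tau_1}-\Cas_{\tau_2}\;.
\end{equation}
We call a representation {\em small\/} if its weights lie in the convex hull of
the Weyl orbit of $\rho$. The representations $\pi^\alpha$ with
$\alpha\in\{0,1\}^r$ are small. So is $X$, which is a multiple of the
irreducible representation with highest weight $\rho$, see~\cite{Ko}. Note that
$\Cas_\pi\le\Cas_X=3|\rho|^2=\frac18\sum f_{ABC}^2=\kappa_G/2$.

For $t\in[0,1]^r$, put $u_k=t_k-\frac12$ and
\begin{equation*}
  \Omega_t=\sum_Ac_A\pi_A^t\;,\qquad
  Z_t=Z(\Omega_t)=\frac{\kappa_G}4-2\sum_AX_A\pi_A^{t(1-t)}\;,\qquad
  w=\sum_ku_k^2\,\<\omega_k,\rho\>\;.
\end{equation*}
We write $Z_*$ for $Z_t$ at the centre $u=0$. By~\eqref{Polar},
\begin{equation}\label{Centre}
  Z_*=\tfrac14\Cas_{X+\pi}+\tfrac14\bigl(\Cas_X-\Cas_\pi\bigr)\;.
\end{equation}

\begin{Lemma}\label{ZLemma}
We have $\frac12Z_*+2w\le Z_t\le Z_*+6w$. For $\lambda\in[-1,1]^m$,
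\begin{equation*}
  T_\lambda Z_*\ge\frac1{32}\sum_i(1-\lambda_i^2)\,|\ad e_i|^2\;.
\end{equation*}
In particular, $EZ_t\ge\delta m/32$.
\end{Lemma}

\begin{proof}
The eigenvalues of $L_k=\sum X_A^*\pi_k(e_A)$ have the form
$\frac12\bigl(|2\rho+\beta|^2-4|\rho|^2-|\omega_k|^2\bigr)-\<\omega_k,\rho\>$,
where $\beta$ is a weight of $V_k$. Let $\beta_0$ be the lowest weight. Because
$2\rho+\beta_0$ is dominant, we have
$|2\rho+\beta_0|\le|2\rho+\beta|\le|2\rho+\omega_k|$. Hence
\begin{equation}\label{Lk}
  -3\<\omega_k,\rho\>\le L_k\le\<\omega_k,\rho\>\;.
\end{equation}
Now
$Z_t=Z_*-2\sum u_k^2L_k=6w+2\sum t_k(1-t_k)\bigl(L_k+3\<\omega_k,\rho\>\bigr)$.
It follows that $Z_*-2w\le Z_t\le Z_*+6w$ and $Z_t\ge6w$, which gives the first
claim.

For the second claim we complete the square as in~\cite{GS}. Put $\lambda_a=1$.
By the Jacobi identity, $\sum(T_\lambda X_A)^*T_\lambda X_A$ is the scalar
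$\frac18\sum\lambda_B^2\lambda_C^2\,|[e_B,e_C]|^2$. Therefore
\begin{equation*}
  T_\lambda\Cas_{X+\pi}=\sum_A(T_\lambda X_A+\pi_A)^*(T_\lambda X_A+\pi_A)
  +\frac18\sum_{B,C}(1-\lambda_B^2\lambda_C^2)\,|[e_B,e_C]|^2\;.
\end{equation*}
Now use~\eqref{Centre}, and~\eqref{Ricci} for the last claim.
\end{proof}

We enlarge the parameter space to $[0,2]^r$. For $x\in[0,2]^r$ put
\begin{equation}\label{Param}
  t_k=\min(x_k,1)\;,\qquad\alpha_k=\min(x_k,2-x_k)\;,\qquad\text{so that}\quad
  (1-t_k)(t_k-\alpha_k)=0\;.
\end{equation}
A continuous family $(\Xi_x)$ of odd selfadjoint elements of $\cA$ is called
{\em periodic\/} if the following holds for each $k$. Whenever $x$ and $x'$
differ only in that $x_k=0$ and $x'_k=2$, we have $\Xi_x=\Xi_{x'}$, and this
element commutes with $\End V_k$.

\begin{Proposition}\label{IndexProp}
Let $(\Xi_x)$ be periodic. Then there are $x\in[0,2]^r$ and a closed imaginary
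scalar one-form $\zeta\in\cA$ such that $D_{\Omega_t-\Xi_x+\zeta}$ has nonzero
kernel.
\end{Proposition}

\begin{proof}
Let $\pi_{r+1},\dots,\pi_l$ be a basis of the characters of the torus factor of
$G$, and put $\zeta=\sum_{k>r}y_k\,\pi_k^{-1}d\pi_k$ with $y_k\in[0,1]$. The
gauge transformation $\pi_k\circ F$ identifies the operators on the two faces of
the parameter cube where the $k$-th coordinate is extremal. We thus obtain a
family over an $l$-dimensional torus. Scaling $\Xi$ to zero does not change its
index and leaves a family of twisted Dirac operators.

The twisting bundle has Chern character
$\prod_k\bigl(\dim\pi_k+F^*\eta_k\cdot z_k\bigr)$. Here $z_k$ generates the
first cohomology of the $k$-th circle, and $\eta_k$ is the odd Chern character
of the map $\pi_k$ from $G$ to a unitary group. By Hodgkin's theorem~\cite{Ho},
$K^*(G)$ is the exterior algebra on the classes of these maps. Hence
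$\eta_1\cdots\eta_l$ is a nonzero multiple of the orientation class of $G$, see
\cite[Section~2.2]{SS}. By the family index theorem (\cite{AS}, and \cite{APS}
if $\dim\hat N$ is odd), the Chern character of the index evaluates on the torus
to
\begin{equation*}
  \pm\bigl(\hat A(\hat N)\,F^*(\eta_1\cdots\eta_l)\bigr)[\hat N]\;.
\end{equation*}
This is a nonzero multiple of the $\hat A$-degree of $f$. So the operators
cannot all be invertible.
\end{proof}

Adding $\zeta$ to a form does not change $Z_\lambda$, because $\zeta$ is closed
and has scalar coefficients.

\section{Some Norm Estimates}\label{NormSect}

The dimension of $H$ may be of order $m^2$. We show that the horizontal part of
the curvature is nevertheless controlled by $m$. In this section, all implied
constants are universal.

For a finite family $(y_A)$ in $\cA$, let $\|(y_A)\|$ be the maximum of its
column norm $\|\sum y_A^*y_A\|^{1/2}$ and its row norm
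$\|\sum y_Ay_A^*\|^{1/2}$. The two agree if each $y_A$ is selfadjoint or
skewadjoint. For $U,U'\in\cA$, we have
\begin{equation*}
  \|(Uy_AU')\|\le\|U\|\,\|(y_A)\|\,\|U'\|\qquad\text{and}\qquad
  \Bigl\|\sum y_AUy'_A\Bigr\|\le\|(y_A)\|\,\|U\|\,\|(y'_A)\|\;.
\end{equation*}

On each simple ideal of $\frg$, the Casimir operator of the adjoint
representation is a constant in $(0,1]$. Let $b_k$ be this constant for the
ideal that belongs to $\omega_k$. It equals $|\vartheta|^2+2\<\vartheta,\rho\>$,
where $\vartheta$ is the highest root. So if $\beta$ is a root of this ideal and
$\nu$ lies in the convex hull of the Weyl orbit of $\rho$, then
\begin{equation}\label{Roots}
  |\beta|^2\le b_k\qquad\text{and}\qquad2\,|\<\nu,\beta\>|\le b_k\;.
\end{equation}

We say that $Y$ {\em moves\/} a selfadjoint operator {\em by at most $p$\/} if
$Y$ maps each eigenspace into the sum of those eigenspaces whose eigenvalue
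differs by at most $p$. Let $\tau$ be a small representation or a tensor product
of two such. If $Y(y)$ depends linearly and $\tau$-equivariantly on $y\in\frg$,
then it changes highest weights by roots or by zero. By~\eqref{Roots},
\begin{equation}\label{Move}
  Y(y)\text{ moves }\Cas_\tau\text{ by at most }4\;.
\end{equation}

Let $X_A^{(p)}$ denote the part of $X_A$ of horizontal degree $p$. Then
$X_i^{(0)}=X_a^{(1)}=0$.

\begin{Lemma}\label{NormLemma}
Let $\alpha\in[-1,1]^r$, and write $\alpha/b=(\alpha_k/b_k)_k$.
\begin{enumerate}
\item The operator matrices with entries $c([e_A,e_B])$,
  $\pi^\alpha([e_A,e_B])$ and $\pi^{\alpha/b}([e_A,e_B])$ have norm $O(1)$.
\item We have $\|(\pi_i^\alpha)_i\|=O(\sqrt m)$ and
  $\|(\pi_A^{u\alpha})_A\|=O(\sqrt w)$.
\item We have $\|(X_A^{(p)})_A\|=O(\sqrt m)$ for $p=1,2$.
\item We have $\bigl\|\iota_B\sum_AX_A\pi_A^\alpha\bigr\|=O(1)$ for each $B$.
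\end{enumerate}
\end{Lemma}

\begin{proof}
For a representation $\tau$, the matrix $\bigl(\tau([e_A,e_B])\bigr)$ is
$\pm\sum\tau(e_C)\otimes\ad e_C$. It is block diagonal with respect to the
ideals of $\frg$. If $\tau$ is small, then by~\eqref{Polar} and~\eqref{Roots},
the block of the ideal belonging to $\omega_k$ has eigenvalues
\begin{equation*}
  \pm\bigl(\<\nu+\rho,\beta\>+\tfrac12(|\beta|^2-b_k)\bigr)=O(b_k)\;,
\end{equation*}
where $\beta$ is a root or zero. Every $\pi^\alpha$ is a difference of two convex
combinations of the small representations $\pi^{\alpha'}$ with
$\alpha'\in\{0,1\}^r$. This proves (1) for the last two matrices. The square of
the first one is $\Cas_{\ad}+2\sum X_C\otimes\ad e_C$, which is $O(1)$ because
$X$ is small.

Next, we have $\pi_i^\alpha=\sum f_{iAB}\,\pi^{\alpha/b}([e_A,e_B])$. Only pairs
$(A,B)$ with a horizontal index contribute. By (1), the family
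$\bigl(\pi^{\alpha/b}([e_A,e_B])\bigr)$ over these pairs has norm $O(\sqrt m)$,
and the first part of (2) follows. For the second part, we may split $u\alpha$
into its positive and negative parts. We use that
$\sum_A\pi_k(e_A)^*\pi_l(e_A)\le\<\omega_k,\omega_l\>$ for $k\ne l$, and that
$\<\omega_k,\omega_l\>\ge0$. For $v\in[0,\infty)^r$, this gives
\begin{equation*}
  \sum_A(\pi_A^v)^*\pi_A^v\le\sum_{k,l}v_kv_l\<\omega_k,\omega_l\>
  +2\sum_kv_k^2\<\omega_k,\rho\>\le3\sum_kv_k^2\<\omega_k,\rho\>\;.
\end{equation*}

To get (3), apply (1) to
$X_A^{(1)}+2X_A^{(2)}=-\frac12\sum_ic([e_A,e_i])\,c_i$, and separate the two
summands using the automorphism $T_{-1}$.

For (4), we may assume that $\alpha\in\{0,1\}^r$. By~\eqref{Polar}
and~\eqref{Move}, $c_B$ moves $L=\sum X_A\pi_A^\alpha$ by at most $2$. So
$s\mapsto e^{isL}c_Be^{-isL}$ has exponential type at most $2$ and is bounded by
$1$ on $\R$. Bernstein's inequality yields $\|[L,c_B]\|\le2$.
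\end{proof}

For $\alpha\in[-1,1]^r$, consider the selfadjoint elements
\begin{equation*}
  K_1^\alpha=\sum_iX_i^{(1)}\pi_i^\alpha\;,\quad
  K_2^\alpha=\sum_iX_i^{(2)}\pi_i^\alpha\;,\quad
  K_3^\alpha=\sum_aX_a^{(2)}\pi_a^\alpha\;,\quad
  \Gamma^\alpha=\sum_ic_i\pi_i^\alpha\;.
\end{equation*}
They are $\frh$-invariant, that is, they commute with all $X_a+\pi_a$. Put
$\nabla_A=[\frac12X_A+\pi_A^t,\,\cdot\,]$ and
$d^t=d^{\Omega_t}=\sum e_A\wedge\nabla_A$. Direct computation gives
\begin{equation}\label{YFormula}
\begin{aligned}
  Y_0&:=Z_t-EZ_t=-2\,(K_1+K_2+K_3)^{t(1-t)}\;,\\
  Y_1&:=d^t\Gamma^\alpha=-2\,(K_1+K_2)^\alpha+(2K_1+4K_2+4K_3)^{t\alpha}\;,\\
  Y_2&:=Q(\Gamma^\alpha)=2\,(K_2+K_3)^{\alpha^2}\;.
\end{aligned}
\end{equation}

\begin{Lemma}\label{KLemma}
Let $\alpha,\alpha',\alpha''\in[-1,1]^r$. Let $K$ be one of $K_1^\alpha$,
$K_2^\alpha$, $K_3^\alpha$, and let $\Gamma=\Gamma^{\alpha'}$.
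\begin{enumerate}
\item For $Y=K$ and $Y=\Gamma$, the families $(\iota_AY)$, $([X_A,Y])$ and
  $([\pi_A^{\alpha''},Y])$ have norm $O(\sqrt m)$.
\item We have $\|K\|=O(m)$, $\|\Gamma\|=O(\sqrt m)$ and $\|[\Gamma,K]\|=O(m)$.
\item We have $\|d^tK\|=O\bigl(\sqrt{m(m+w)}\bigr)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use Lemma~\ref{NormLemma} throughout. In (1), all entries are selfadjoint or
skewadjoint, so it suffices to bound column norms. The column
$\iota_A(K_1^\alpha+K_2^\alpha)=\frac12\sum_ic([e_i,e_A])\pi_i^\alpha$ has norm
$O(\sqrt m)$, and $T_{-1}$ separates its two summands. Moreover
$\iota_aK_3^\alpha=0$, and
$\iota_i(K_1^\alpha+K_2^\alpha+K_3^\alpha)=\iota_i\sum X_A\pi_A^\alpha$ is
$O(1)$ for each $i$. This bounds $(\iota_AK)$. Next,
\begin{equation*}
  [X_A,K]=\sum_Bc([e_A,e_B])\,\iota_BK+\sum_{B,C}f_{ABC}\,\iota_C\iota_BK\;.
\end{equation*}
Both terms have column norm $O(\sqrt m)$, since
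$\sum(\iota_C\iota_BK)^*\iota_C\iota_BK$ is the part of Clifford degree zero of
$\sum(\iota_BK)^*\iota_BK$. Write $K=\sum\xi_B\pi_B^\alpha$, where each $\xi_B$
is $X_B^{(1)}$, $X_B^{(2)}$ or zero. Then
$[\pi_A^{\alpha''},K]=\sum_B\pi^{\alpha\alpha''}([e_A,e_B])\,\xi_B$ has column
norm $O(\sqrt m)$ as well. For $\Gamma$, the three families are
$(\pi_i^{\alpha'})$, $\bigl(\sum_ic([e_A,e_i])\pi_i^{\alpha'}\bigr)$ and
$\bigl(\sum_i\pi^{\alpha'\alpha''}([e_A,e_i])c_i\bigr)$. This proves (1).

Claim (2) follows because $\sum c_i\iota_iK$ equals $K$ or $2K$, and
\begin{equation*}
  \Gamma^2=Q(\Gamma)-\sum_i(\pi_i^{\alpha'})^2\;,\qquad
  [\Gamma,K]=\sum_i\bigl(c_i[\pi_i^{\alpha'},K]-2(\iota_iK)\,\pi_i^{\alpha'}\bigr)\;.
\end{equation*}

By (1), $\sum e_i\wedge\nabla_iK=O(m)$. By invariance,
$\nabla_aK=[\pi_a^u,K]=\sum_B\xi_B\,\pi^{u\alpha}([e_a,e_B])$. Hence
\begin{equation*}
  \sum_ae_a\wedge\nabla_aK=\sum_{B,C}\xi_B\,c([e_B,e_C]_\frh)\,\pi_C^{u\alpha}
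  -\sum_{a,B}(\iota_a\xi_B)\,\pi^{u\alpha}([e_a,e_B])\;.
\end{equation*}
The matrix $\bigl(c([e_B,e_C]_\frh)\bigr)$ is the mean of
$\bigl(c([e_B,e_C])\bigr)$ and its image under $T_{-1}$, so it is bounded. The
only nonzero $\iota_a\xi_B$ are of the form $\frac12c([e_i,e_a])$, and these
form a family of norm $O(\sqrt m)$. Thus both sums are $O(\sqrt{mw})$, which
proves (3).
\end{proof}

Simple factors that are almost flat need a little care. Call $k$ {\em heavy\/}
if $b_k\ge m^{-3}$, and put
\begin{equation*}
  \Lambda=\frac12\sum_{k\text{ heavy}}\bigl(L_k+3\<\omega_k,\rho\>\bigr)\;,
  \qquad w'=\sum_{k\text{ heavy}}u_k^2\,\<\omega_k,\rho\>\;.
\end{equation*}
For the Killing metric, simply $\Lambda=Z_*$ and $w'=w$.

\begin{Lemma}\label{LambdaLemma}
We have $0\le\Lambda\le Z_*\le\Lambda+1$ and $w'\le w\le w'+1$. Each of $c_A$,
$X_A$ and $\pi_A^\alpha$ moves $\Lambda$ by at most $2$. If $m\ge36$ and
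$t_k\in\{0,1\}$ for some heavy $k$, then $w'\ge m^{-6}$.
\end{Lemma}

\begin{proof}
The sum of $\<\omega_k,\rho\>$ over one simple ideal is $b_k/24$ times its
dimension. So the first claim follows from~\eqref{Lk} and~\eqref{Normal}. The
operator $\Lambda$ is given by~\eqref{Centre}, with Casimir operators taken over
the heavy ideals. So the second claim follows as in~\eqref{Move}. Let $\beta_k$
be the $k$-th simple root. Summing over all roots $\beta$ gives
$b_k|\beta_k|^2=\sum\<\beta,\beta_k\>^2\le\frac94m^2|\beta_k|^4$. Hence
$\<\omega_k,\rho\>\ge\frac14|\beta_k|^2\ge b_k/(9m^2)$, which implies the last
claim.
\end{proof}

\section{A Cut-off in the Clifford Algebra}\label{CutSect}

We construct an operator $R$ that varies slowly, is almost zero where $Z_*$ is
small, and is almost the identity on average. From now on, implied constants may
depend on $\delta$ but on nothing else, and $m$ is large in terms of $\delta$.
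We write $\negl$ for a quantity that is $O(m^{-p})$ for every fixed $p$.

Fix $x\in[0,2]^r$, define $t$ and $\alpha$ by~\eqref{Param}, and put
$\Gamma=\Gamma^\alpha$. Let $\sigma=\delta/1024$ and $\varepsilon=\sigma/100$.
By Lemma~\ref{ZLemma},
\begin{equation}\label{Mean}
  EZ_t\ge32\,\sigma m\;.
\end{equation}
Fix a smooth function $\varphi\colon\R\to[0,1]$ that is supported in
$(-\varepsilon^2,\varepsilon^2)$ and equals $1$ on $[0,\varepsilon^2/2]$. With
$Y_0$, $Y_1$, $Y_2$ as in~\eqref{YFormula}, define
\begin{equation*}
  \Theta=m^{-2}\bigl(Y_0^2+Y_1^2+Y_2^2\bigr)\;,\qquad R=\varphi(\Theta)\;,\qquad
  \Xi^{(0)}=R\,\Gamma R\;.
\end{equation*}
Then $R$ is even, $\|\Theta\|=O(1)$, and $\|Y_pR\|\le\varepsilon m$ for
$p=0,1,2$.

\begin{Lemma}\label{SlowLemma}
Let $\Xi$ be odd and selfadjoint with $\Xi-\Xi^{(0)}=\negl$, and let
$\Omega=\Omega_t-\Xi$. Then
\begin{equation*}
  \|Z(\Omega)-Z_t\|\le3\varepsilon(m+w)\;,\qquad
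  \|\iota_1Z(\Omega)\|=O\bigl(\sqrt{m+w}\bigr)\;,\qquad
  \|(\iota_A\iota_1\Omega)_A\|=O(1)\;.
\end{equation*}
\end{Lemma}

\begin{proof}
The norms of $d^t$ and of the quadratic map $Q$ grow at most polynomially in
$m$, so we may assume that $\Xi=\Xi^{(0)}$. The definition of
$e_A\wedge$ gives the product rule
\begin{equation}\label{Leibniz}
  d^t(YY')=(d^tY)Y'+(-1)^{|Y|}Y\,d^tY'
  +\sum_A\bigl((-1)^{|Y|}\nabla_AY\,\iota_AY'-\iota_AY\,\nabla_AY'\bigr)\;.
\end{equation}
Together with Lemma~\ref{KLemma}, it shows that $U=\Theta$ satisfies
\begin{equation}\label{Slow}
\begin{gathered}
  \|(\iota_AU)\|+\|(\nabla_AU)\|+\|([\pi_i^\alpha,U])\|=O(m^{-1/2})\;,\\
  \|[\Gamma,U]\|=O(1)\;,\qquad\|d^tU\|=O\bigl(\sqrt{1+w/m}\bigr)\;.
\end{gathered}
\end{equation}
Apply each of these operations to the equation $\dot U_s=i\Theta U_s$ for
$U_s=e^{is\Theta}$. For the derivations, Duhamel's formula gives the same bounds
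for $U_s$ with an extra factor $|s|$. For $d^t$, it gives the extra factor
$|s|+s^2$ because of~\eqref{Leibniz}. By Fourier inversion, \eqref{Slow} holds
for $U=R$.

Now~\eqref{Leibniz} yields $d^t\Xi=RY_1R+O(\sqrt{m+w})$. The family
$(\iota_A\Xi)$ differs from $(R\,\iota_A\Gamma\,R)$ by a family of norm $O(1)$.
Commuting $R$ with $\Gamma$ and with $\iota_i\Gamma=\pi_i^\alpha$, we find
$Q(\Xi)=R^2Y_2R^2+O(\sqrt m)$. By~\eqref{Shift},
\begin{equation*}
  Z(\Omega)=EZ_t+Y_0-RY_1R+R^2Y_2R^2+O\bigl(\sqrt{m+w}\bigr)\;.
\end{equation*}
This gives the first estimate. The second follows because $\iota_1EZ_t=0$,
$\iota_1Y_p=O(\sqrt m)$ and $\|\iota_1R\|\,\|Y_p\|=O(\sqrt m)$. Finally,
$\iota_A\iota_1\Omega=\iota_1\iota_A\Xi$, and the family
$\iota_1(R\,\iota_A\Gamma\,R)$ has norm at most
$2\|\iota_1R\|\,\|(\pi_i^\alpha)\|=O(1)$.
\end{proof}

The remaining properties of $R$ come from a standard finite propagation
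argument.

\begin{Lemma}\label{PropLemma}
Let $\Theta'$ be a selfadjoint operator of norm $O(1)$ on a finite-dimensional
Hilbert space. Let $\cH_0\subset\dots\subset\cH_q$ be subspaces with
$\Theta'\cH_p\subset\cH_{p+1}$ for $p<q$, where $m=O(q)$. Assume that
$\varphi(\<\Theta'\psi,\psi\>)$ has the same value $\varphi_0$ for all unit
vectors $\psi\in\cH_q$. Then the restriction of $\varphi(\Theta')-\varphi_0$ to
$\cH_0$ has norm $\negl$.
\end{Lemma}

\begin{proof}
The compression $\Theta''$ of $\Theta'$ to $\cH_q$ satisfies
$\varphi(\Theta'')=\varphi_0$. For a polynomial $h$ of degree at most $q$, the
operators $h(\Theta')$ and $h(\Theta'')$ agree on $\cH_0$. By Jackson's
theorem~\cite{DL}, we can choose $h$ such that $h-\varphi=\negl$ on a fixed
interval containing both spectra.
\end{proof}

Let $P$ be the spectral projection of $\Lambda$ for $[0,\sigma m]$. It does not
depend on $x$. The maps $T_s$ form the fermionic Ornstein--Uhlenbeck semigroup
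in the horizontal variables, see~\cite{CL}. Part (2) below is a concentration
inequality for this semigroup with operator coefficients.

\begin{Lemma}\label{ConcLemma}
\begin{enumerate}
\item If $w\le\sigma m$, then $\|RP\|=\negl$.
\item There is $s_0=s_0(\delta)\in(0,1)$ such that for $0\le s\le s_0$ and all
  $Y\in\cA$, the images under $T_s$ of $Y(1-R)$, $(1-R)Y$, $YP$ and $PY$ have
  norm $\negl\,\|Y\|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma~\ref{LambdaLemma}, $\Theta$ moves $\Lambda$ by at most $12$. Let
$\cH_p$ be the spectral subspace of $\Lambda$ for $[0,\sigma m+12p]$, and let
$q=\lfloor\sigma m/12\rfloor$. For a unit vector $\psi\in\cH_q$,
Lemma~\ref{ZLemma} and~\eqref{Mean} give
\begin{equation*}
  \<Y_0\psi,\psi\>\le(2\sigma m+1)+6\sigma m-32\sigma m\le-\sigma m\;.
\end{equation*}
Hence $\<\Theta\psi,\psi\>\ge\sigma^2>\varepsilon^2$, and Lemma~\ref{PropLemma}
proves (1).

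For (2), let $\mathcal F$ be the exterior algebra of $\frp\otimes\C$, with
creation operators $a_i^*$ and parity operator $J$. Define a $*$-representation
$\Phi$ of $\cA$ on $S\otimes V\otimes\mathcal F$ by letting $\End V$ act on $V$
and
\begin{equation*}
  \Phi(c_a)=c_aJ\;,\qquad\Phi(c_i)=s\,c_iJ+\sqrt{1-s^2}\,(a_i^*-a_i)\;.
\end{equation*}
Let $\mathcal F_n$ be the subspace of $S\otimes V\otimes\mathcal F$ of exterior
degree at most $n$. The compression of $\Phi(Y)$ to $\mathcal F_0=S\otimes V$ is
$T_sY$.

Let $K$ be as in Lemma~\ref{KLemma}, and let $\psi\in\mathcal F_n$ be a unit
vector. The family $y_i=\Phi(\iota_iK)$ has norm $O(\sqrt m)$. Each $y_i$ maps
$\mathcal F_n$ to $\mathcal F_{n+1}$ and anticommutes with $a_i$. Since
$\sum a_i^*a_i$ counts the exterior degree, we have
\begin{equation*}
  \Bigl\|\sum a_i^*y_i\psi\Bigr\|\le\sqrt{n+2}\;\|(y_i)\|\qquad\text{and}\qquad
  \Bigl\|\sum a_iy_i\psi\Bigr\|=\Bigl\|\sum y_ia_i\psi\Bigr\|
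  \le\sqrt n\;\|(y_i)\|\;.
\end{equation*}
Because $\sum\Phi(c_i)y_i$ is $\Phi(K)$ or $2\Phi(K)$, it follows that
$\|\Phi(K)\psi\|=O\bigl(sm+\sqrt{(n+2)m}\bigr)$. Thus
\begin{equation*}
  \<\Phi(\Theta)\psi,\psi\>=O\Bigl(s^2+\frac{n+2}m\Bigr)
\end{equation*}
with a universal constant. If $s_0$ is small enough, this is at most
$\varepsilon^2/2$ for $s\le s_0$ and $n\le s_0^2m$. Lemma~\ref{PropLemma} with
$\cH_p=\mathcal F_{4p}$ shows that $\Phi(1-R)$ has norm $\negl$ on
$\mathcal F_0$. This proves the claim for $Y(1-R)$. For $YP$, choose $x$ with
$w=0$, write $YP=YP(1-R)+YPR$, and use (1). The other two cases follow by taking
adjoints.
\end{proof}

The map $s\mapsto T_sY$ is a polynomial of degree at most $m$ whose
coefficients are the homogeneous parts of $Y$. Put
$\|Y\|_0=\max_{0\le s\le s_0}\|T_sY\|$. Markov's inequality~\cite{DL} bounds the
first two derivatives of this polynomial, so
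\begin{equation}\label{Markov}
  \|\Pi Y\|=O(m^2)\,\|Y\|_0\;,\qquad
  \|T_s(Y-\Pi Y)\|=O(m^4)\,s^2\,\|Y\|_0\quad\text{for }0\le s\le s_0\;.
\end{equation}

\section{The Perturbed Family}\label{FamilySect}

The form $\Xi^{(0)}$ has the properties we want up to errors $\negl$. Two of
them have to hold exactly, because $\lambda_1$ is unbounded and because $Z_*$
has a kernel. We achieve this by a small correction.

\begin{Proposition}\label{FamilyProp}
There is a periodic family $\Xi=\Xi_x$ such that
\begin{enumerate}
\item $\Xi-\Xi^{(0)}=\negl$ and $\|\Gamma-\Xi\|_0=\negl$,
\item $\Pi\,\Xi=\Gamma$, and
\item $Z(\Omega_t-\Xi)\ge\frac12Z_t\ge\frac14Z_*+w$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Because $\Gamma-\Xi^{(0)}=(1-R)\Gamma+R\,\Gamma(1-R)$,
Lemma~\ref{ConcLemma} gives $\|\Gamma-\Xi^{(0)}\|_0=\negl$. By~\eqref{Markov},
the form
\begin{equation*}
  \Xi^{(1)}=\Xi^{(0)}+\Pi\bigl(\Gamma-\Xi^{(0)}\bigr)
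\end{equation*}
satisfies (1) and (2).

Put $P'=1-P$. By Lemma~\ref{ConcLemma} and~\eqref{Markov}, the linear map
$Y\mapsto\Pi(P'YP')$ on the image of $\Pi$ differs from the identity by $\negl$.
So there is a unique $Y$ in this image such that
\begin{equation*}
  \Xi^{(2)}=P'\bigl(\Xi^{(0)}+Y\bigr)P'
\end{equation*}
satisfies (2). By uniqueness, $Y$ is odd and selfadjoint, and it depends
continuously on $x$. If $w\le\sigma m$, then $P'\Xi^{(0)}P'-\Xi^{(0)}=\negl$ by
Lemma~\ref{ConcLemma}~(1). In this case $Y=\negl$, so $\Xi^{(2)}$ satisfies (1)
as well.

Choose a continuous function $\chi\colon\R\to[0,1]$ that equals $1$ on
$[0,\frac12m^{-6}]$ and vanishes on $[m^{-6},\infty)$. Define
\begin{equation*}
  \Xi=\bigl(1-\chi(w')\bigr)\,\Xi^{(1)}+\chi(w')\,\Xi^{(2)}\;.
\end{equation*}
If $\chi(w')\ne0$, then $w\le2\le\sigma m$. Hence $\Xi$ satisfies (1) and (2).

We check periodicity. If $x_k\in\{0,2\}$, then $\alpha_k=t_k(1-t_k)=0$.
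By~\eqref{YFormula}, the elements $\Gamma$, $R$, $\Xi^{(0)}$ and $\Xi^{(1)}$
commute with $\End V_k$ and are the same for both values of $x_k$. The number
$w'$ is the same, too. If $k$ is heavy, then $\chi(w')=0$ by
Lemma~\ref{LambdaLemma}. Otherwise $P$ commutes with $\End V_k$, and by
uniqueness so does $\Xi^{(2)}$.

It remains to prove (3). If $w\ge\sigma m$, then $Z_t\ge2w\ge\sigma(m+w)$, and
Lemma~\ref{SlowLemma} suffices. So let $w\le\sigma m$, and consider
\begin{equation*}
  \Delta=Z\bigl(\Omega_t-\Xi^{(2)}\bigr)-Z_t
  =-d^t\Xi^{(2)}+Q\bigl(\Xi^{(2)}\bigr)\;.
\end{equation*}
By Lemma~\ref{SlowLemma}, $\|\Delta\|\le6\varepsilon m$. In each summand of
$\Delta$, at most two factors $c_A$, $X_A$ or $\pi_A^t$ stand to the right of
the last factor $\Xi^{(2)}$. Since $\Xi^{(2)}P=0$, Lemma~\ref{LambdaLemma} shows
that $\Delta$ vanishes on the spectral subspace of $\Lambda$ for
$[0,\sigma m/2]$. As $\Delta$ is selfadjoint,
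\begin{equation*}
  \Delta\ge-\frac{12\,\varepsilon}\sigma\,\Lambda\ge-\frac14\,Z_t\;.
\end{equation*}
If $w'\le\frac12m^{-6}$, then $\Xi=\Xi^{(2)}$, and we are done. Otherwise
$Z_t\ge2w\ge m^{-6}$. Replacing $\Xi^{(2)}$ by $\Xi$ changes $\Delta$ by
$\negl$, which is then absorbed by $\frac14Z_t$.
\end{proof}

\section{Proof of the Comparison Theorem}\label{ProofSect}

We show that the curvature term of the perturbed family is nonnegative for
every area-nonincreasing differential. Theorem~\ref{MainThm} and its corollaries
follow from this.

\begin{Proposition}\label{EstimateProp}
Let $m\ge m_0(\delta)$, let $\Omega=\Omega_t-\Xi_x$ with $\Xi_x$ as in
Proposition~\ref{FamilyProp}, and let $\lambda$ satisfy~\eqref{Area}. If
$\lambda_1\le1$, then
\begin{equation*}
  Z_\lambda(\Omega)\ge\frac1{128}\sum_i(1-\lambda_i^2)\,|\ad e_i|^2\;.
\end{equation*}
If $\lambda_1>1$, then $Z_\lambda(\Omega)$ is positive definite.
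\end{Proposition}

\begin{proof}
Neither $\Xi_x$ nor any of our constants depends on the choice of the basis
$(e_i)$. For $\mu\in[0,1]^m$, Proposition~\ref{FamilyProp}~(3) and
Lemma~\ref{ZLemma} give
\begin{equation}\label{Gain}
  T_\mu Z(\Omega)\ge w+\frac1{128}\sum_i(1-\mu_i^2)\,|\ad e_i|^2\;.
\end{equation}
The first claim now follows from Lemma~\ref{ConcaveLemma}~(2).

Let $\lambda_1=1/s>1$. Then $\lambda_i\le s$ for $i\ge2$. By
Lemma~\ref{ConcaveLemma}~(2), it is enough to treat
$\lambda=(1/s,s,\dots,s)$. We distinguish two cases, separated by a constant
$s_1=s_1(\delta)\in(0,s_0]$ that will be fixed in the first case.

Assume first that $s\le s_1$. Write $\Omega=\Omega'+\Xi'$ with
$\Omega'=\Omega_t-\Gamma$ and $\Xi'=\Gamma-\Xi$. By~\eqref{Shift},
\begin{equation}\label{Wild}
  Z_\lambda(\Omega)=T_\lambda Z(\Omega')+T_\lambda\,d^{\Omega'}\Xi'
  +Q(T_\lambda\Xi')\;.
\end{equation}
We have $Z(\Omega')=EZ_t+K$ with $K=Y_0-Y_1+Y_2$. By~\eqref{YFormula}, the part
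of $K$ of horizontal degree one is $-2K_1^{(1-t)(t-\alpha)}$, which vanishes
by~\eqref{Param}. So $K$ has horizontal degree two, and by Lemma~\ref{KLemma},
\begin{equation*}
  T_\lambda K=s^2K+(1-s^2)\,c_1\iota_1K=O\bigl(s^2m+\sqrt m\bigr)\;.
\end{equation*}
In view of~\eqref{Mean}, we can fix $s_1$ such that
$T_\lambda Z(\Omega')\ge16\,\sigma m$.

For every $Y\in\cA$, we have
$T_\lambda Y=T_sY+(s^{-2}-1)\,c_1\iota_1T_sY$. If $\Pi Y=0$,
then~\eqref{Markov} implies that
\begin{equation}\label{Uniform}
  \|T_\lambda Y\|=O(m^4)\,\|Y\|_0\;,
\end{equation}
uniformly as $s\to0$. By Proposition~\ref{FamilyProp}, $\Pi\,\Xi'=0$ and
$\|\Xi'\|_0=\negl$. Because $\frh$ is a subalgebra, \eqref{dFormula} shows that
$d^{\Omega'}=d_0+d_1+d_2$, where $d_p$ raises the horizontal degree by $p$ and
has norm at most polynomial in $m$. Hence $\Pi\,d^{\Omega'}\Xi'=0$. From
$T_sd^{\Omega'}=(d_0+sd_1+s^2d_2)T_s$, we also get
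$\|d^{\Omega'}\Xi'\|_0=\negl$. By~\eqref{Uniform}, the last two terms
in~\eqref{Wild} are $\negl$. Thus $Z_\lambda(\Omega)>0$.

Now assume that $s_1\le s<1$. By Lemmas~\ref{ConcaveLemma}~(1)
and~\ref{SlowLemma}, there is a constant $C=C(\delta)$ such that
\begin{equation*}
  Z_{(1/s,1,\dots,1)}(\Omega)\ge Z(\Omega)-C\,(1-s)\sqrt{m+w}\;.
\end{equation*}
Apply Lemma~\ref{ConcaveLemma}~(2) and~\eqref{Gain} with $\mu=(1,s,\dots,s)$.
Since $\sum_{i\ge2}|\ad e_i|^2\ge2\delta m-1$, we obtain
\begin{equation*}
  Z_\lambda(\Omega)\ge(1-s)\Bigl(w+\frac{2\delta m-1}{128}-C\sqrt{m+w}\Bigr)\;.
\end{equation*}
For large $m$, this is positive for all $w\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Let $f\colon N\to M$ be a comparison map. By Propositions~\ref{IndexProp}
and~\ref{FamilyProp}, there is a spinor $\psi\ne0$ on $\hat N$ with
$D_\Omega\psi=0$ for some $\Omega=\Omega_t-\Xi_x+\zeta$. Lemma~\ref{BLWLemma}
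gives
\begin{equation*}
  0\ge\int_{\hat N}\Bigl(|\nabla'\psi|^2+\frac{\bar\kappa-\kappa}4\,|\psi|^2
  +\<Z_\lambda(\Omega)\psi,\psi\>\Bigr)\;.
\end{equation*}
All three terms are nonnegative, the last one by
Proposition~\ref{EstimateProp}, so they vanish identically. As $\nabla'$ is
unitary, $|\psi|$ is a nonzero constant on some component of $\hat N$. This
component maps onto $N$, and therefore $\bar\kappa=\kappa$ everywhere.

Moreover, Proposition~\ref{EstimateProp} shows that $\lambda_1\le1$ and
$(1-\lambda_i^2)|\ad e_i|^2=0$ for all $i$, at every point. If $\Ric>0$, then
$|\ad e_i|>0$ by~\eqref{Ricci}. Hence $\lambda_1=\dots=\lambda_m=1$, and $f$ is
a Riemannian submersion.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{StandardCor} and~\ref{StableCor}]
For the Killing metric, $b=1$ and $\Ric\ge\frac14g$ by~\eqref{Ricci}. So we may
take $m_0=m_0(\frac14)$. On a simple group, all bi-invariant metrics are
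proportional, and $H\ne G$ implies $\dim G\le m^2$. Only finitely many compact
connected simple groups have dimension less than $m_0^2$.

For $M^k$, the ratio $\kappa/(bm)$ does not depend on $k$. The $k$-sphere of
radius $\sqrt k$, regarded as a quotient of $\SO(k+1)$, has $\kappa=k-1$ and
$b\le2$. So for its product with $M$, the ratio stays bounded away from zero as
$k\to\infty$. In both cases, Theorem~\ref{MainThm} applies for large $k$.
\end{proof}

\end{document}
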